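# All effective energies of high-contrast convex composites

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all Γ-limits of geometrically linear composites made from given convex laws, when geometry and contrast are unrestricted. The result holds in every dimension $d\ge2$ and for every growth exponent $1<p<\infty$. For Norton–Hoff materials, the limits are exactly the lower semicontinuous functionals that vanish on rigid motions and satisfy Kwapień's matrix inequalities, and two phases suffice. We also determine all limits obtained by reinforcing a fixed matrix on sets of vanishing volume. The main tool is that a dilute suspension of rigid cubes can impose any closed linear constraint compatible with rigid motions.

## 1. Introduction

### 1.1 The problem and previous results

Let $e(u)=\frac12(\nabla u+\nabla u^T)$. Bellieud [1] computes the limit of

$$
E_n(u)=\int_{\Omega\setminus K_n} f(e(u))\,dx+l_n\int_{K_n} g(e(u))\,dx,\qquad |K_n|\to0, \tag{1}
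$$

when $d=3$, the laws $f,g$ are convex with growth $p$, and $K_n$ consists of parallel fibres. He finds stretching, bending and torsion terms and, for $p\le2$, a nonlocal capacitary term. The question behind such computations is which energies can arise at all.

The best previous answers concern linear materials.

- Milton and Cherkaev [13] showed that every positive definite elasticity tensor is realizable.
- Camar-Eddine and Seppecher [5] proved that in dimension three the closure of the linear elasticity functionals consists of all nonnegative lower semicontinuous quadratic functionals vanishing on rigid motions.
- The responses of linear spring networks, including planar ones, are characterized in [8, 14].
- Bogdan [2] characterizes the effective tensors of a linear solid with voids or rigid inclusions for $d=2,3$.

For nonlinear laws with unbounded coefficients, limits are known for particular geometries, as in [1]. They are also known to be local under integral bounds on the coefficients [4]. To my knowledge, no characterization of the possible limits was available for a nonquadratic law. Nor was one available for dilute reinforcements of a prescribed planar matrix, even a linear one. We solve both problems.

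### 1.2 Setting

Throughout, $d\ge2$, $1<p<\infty$, $Y=(0,1)^d$, and $\Omega\subset\mathbb R^d$ is a bounded connected Lipschitz domain. Fields take values in $\mathbb R^d$. We write $\mathbb S$ for the symmetric $d\times d$ matrices, $\mathcal R$ for the infinitesimal rigid motions, and $\mathbf e_j$ for standard basis vectors. We use Korn's inequality $\|u-\Pi u\|_{1,p}\le C\|e(u)\|_p$, where $\Pi$ is the $L^2$-orthogonal projection onto $\mathcal R$.

A **law** is a convex function $g:\mathbb S\to[0,\infty)$ that vanishes exactly at $0$ and satisfies $c|\xi|^p-C\le g(\xi)\le C(1+|\xi|^p)$ for some $c,C>0$. Given a nonempty family $\mathcal G$ of laws, a **$\mathcal G$-composite** is a functional

$$
E(u)=\sum_k a_k\int_{\Omega_k}g_k(e(u))\,dx,\qquad a_k>0,\quad g_k\in\mathcal G,
$$

where $(\Omega_k)$ is a finite measurable partition of $\Omega$. It is extended by $+\infty$ to $L^p\setminus W^{1,p}$. The homogeneous composite with density $f$ is denoted by $E_f$.

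A **dilute reinforcement** of $f\in\mathcal G$ is a sequence of $\mathcal G$-composites whose densities equal $f$ outside sets of measure tending to zero, and are bounded below by $c|\xi|^p-C$ with $c,C>0$ fixed. Sequence (1) is an example when $l_n\to\infty$. The word **limit** means Γ-limit in the strong topology of $L^p$.

For $u=(u_1,\dots,u_n)$ and $c\in\mathbb R^n$, put $c\cdot u=\sum_jc_ju_j$. A **test** $\Delta$ consists of numbers $\beta_1,\dots,\beta_n\ge0$ and finitely many pairs $(\alpha_i,c^i)\in(0,\infty)\times\mathbb R^n$, possibly none. A $[0,\infty]$-valued function $G$ on a vector space **passes** $\Delta$ if

$$
\sum_i\alpha_i\,G(c^i\cdot u)\le\sum_j\beta_j\,G(u_j)\qquad\text{whenever all }G(u_j)<\infty .
$$

A **$\mathcal G$-test** is a test passed by every law in $\mathcal G$. The convexity inequalities are always $\mathcal G$-tests. For $\xi\in\mathbb S^n$, set

$$
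\Delta g(\xi)=\sum_j\beta_jg(\xi_j)-\sum_i\alpha_ig(c^i\cdot\xi).
$$

The quasiconvex envelope of a continuous $H:\mathbb S^n\to[0,\infty)$ is

$$
QH(\xi)=\inf_{\varphi_j\in W_0^{1,\infty}(Y)}\int_YH\big(\xi_1+e(\varphi_1),\dots,\xi_n+e(\varphi_n)\big)\,dy .
$$

### 1.3 Results

For a compact set $K\subset\Omega$, let $V(K)=\{u\in W^{1,p}: e(u)=0\text{ a.e. on }K\}$.

**Theorem 1 (every constraint is realizable).** Let $V$ be a closed subspace of $W^{1,p}$ containing $\mathcal R$. There are finite unions $K_n\subset\Omega$ of disjoint closed cubes, with $|K_n|\to0$, such that:

1. if $v_n\in V(K_n)$ converge weakly in $W^{1,p}$ along a subsequence, the limit lies in $V$;
2. every $u\in V$ is the strong $W^{1,p}$-limit of some $u_n\in V(K_n)$.

For $u$ in a prescribed countable subset of $V$, one can take $u_n=u$ on $\partial\Omega$.

**Theorem 2 (closure theorem).** Let $\mathcal G$ be any nonempty family of laws, and let $F:L^p\to[0,\infty]$.

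**(a)** $F$ is a limit of $\mathcal G$-composites if and only if it is lower semicontinuous, vanishes on $\mathcal R$, and passes every $\mathcal G$-test.

**(b)** $F$ is the limit of a dilute reinforcement of $f\in\mathcal G$ if and only if it is lower semicontinuous, vanishes on $\mathcal R$, has $\operatorname{dom}F\subset W^{1,p}$, and satisfies

$$
\sum_i\alpha_iF(c^i\cdot u)+\int_\Omega Q\Delta f\big(e(u_1),\dots,e(u_n)\big)\,dx\le\sum_j\beta_jF(u_j) \tag{2}
$$

for every $\mathcal G$-test $\Delta$ and all $u_j\in\operatorname{dom}F$.

In both cases the sequence can be chosen to converge in the sense of Mosco. It can also be chosen so that each $u$ in a prescribed countable subset of $\operatorname{dom}F\cap W^{1,p}$ has a recovery sequence equal to $u$ on $\partial\Omega$.

The inequalities (2) are bounds of the type used in the translation method [12]. Part (b) says that these bounds are complete.

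For Norton–Hoff materials the tests are explicit. Say that $G$ satisfies $(K_p)$ if $G(tu)=|t|^pG(u)$ for $t\ne0$ and

$$
\sum_iG\Big(\sum_jA_{ij}u_j\Big)\le\sum_jG(u_j)\qquad\text{for every real matrix with }\|A\|_{\ell^p\to\ell^p}\le1 .
$$

By results of Kwapień [11] and Hernandez [9], the $p$-th power of a Banach norm satisfies $(K_p)$ exactly when the space is isometric to a subspace of a quotient of an $L^p$ space. Our proofs do not use this fact.

A **power law** is a law satisfying $(K_p)$. Every Norton–Hoff law $(\xi:\mathbb C\xi)^{p/2}$ with $\mathbb C$ positive definite is a power law, since it equals $\mathbb E|\xi:Z|^p$ for a suitable Gaussian matrix $Z$.

**Theorem 3 (two Norton–Hoff phases).** Let $f,g$ be power laws, and fix any positive sequence $l_n\to\infty$.

**(a)** $F$ is a limit of $\{f,g\}$-composites if and only if it is lower semicontinuous, vanishes on $\mathcal R$, and satisfies $(K_p)$. Every such $F$ is a limit of two-phase energies $a_n\int_{\Omega\setminus K_n}f(e(u))+l_n\int_{K_n}g(e(u))$ with $|K_n|\to0$.

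**(b)** $F$ is the limit of a sequence (1) if and only if it is as in (a), has $\operatorname{dom}F\subset W^{1,p}$, and satisfies

$$
\sum_iF((Au)_i)+\int_\Omega QH_A(e(u))\,dx\le\sum_jF(u_j),\qquad H_A(\xi)=\sum_jf(\xi_j)-\sum_if((A\xi)_i),
$$

whenever $\|A\|_{\ell^p\to\ell^p}\le1$ and all $u_j\in\operatorname{dom}F$.

The additional conclusions of Theorem 2 hold for these two-phase sequences.

**Corollary 4.**

1. *Arbitrary added energies.* Let $f\in\mathcal G$. Let $G:W^{1,p}\to[0,\infty]$ be lower semicontinuous, vanish on $\mathcal R$, and pass all $\mathcal G$-tests. Then $E_f+G$ is the limit of a dilute reinforcement of $f$. If $f,g$ are power laws and $G$ satisfies $(K_p)$, a sequence (1) suffices.
2. *Linear elasticity.* Let $p=2$ and let $f,g$ be positive definite quadratic forms. In every dimension $d\ge2$, the limits of $\{f,g\}$-composites are exactly the nonnegative lower semicontinuous quadratic functionals vanishing on $\mathcal R$. The limits of (1) with $l_n\to\infty$ are exactly those that also satisfy $F\ge E_f$.
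3. *All convex energies.* If $\mathcal G$ is the family of all laws, the limits are exactly the nonnegative convex lower semicontinuous functionals vanishing on $\mathcal R$.
4. *Effective creep laws.* Let $f,g$ be power laws. A function $W:\mathbb S\to[0,\infty)$ is a pointwise limit of periodic homogenized laws of two-phase mixtures of multiples of $f$ and $g$ if and only if it satisfies $(K_p)$.

For example, stiff inclusions of vanishing volume can add to a Norton–Hoff matrix any of the energies

$$
\int_\Omega|\nabla^ku|^p\,dx\quad(k\ge2),\qquad\iint_{\Omega\times\Omega}\rho(x,y)\,|(u(x)-u(y))\cdot(x-y)|^p\,dx\,dy\quad(\rho\ge0).
$$

Thus nonlocal effects occur for every exponent, and the threshold $p=2$ in [1] is a feature of the geometry studied there. They also occur in the plane, where equicoercive scalar diffusion energies have only local limits [3].

On the other hand, the naive nonlinear analogue of [5] and [13] is false. Condition $(K_p)$ contains Clarkson's inequality

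$$
G(u+v)+G(u-v)\le\max(2,2^{p-1})\,\big(G(u)+G(v)\big).
$$

The convex, isotropic, $p$-homogeneous law $(\sum_i|\lambda_i(\xi)|)^p$, where the $\lambda_i$ are the eigenvalues, violates it at $\mathbf e_1\otimes\mathbf e_1$ and $\mathbf e_2\otimes\mathbf e_2$. Norton–Hoff composites of exponent $p$ cannot approximate this law.

## 2. A truss inside one cube

A **truss** is a finite family of nondegenerate segments, called bars. We identify it with its union. The **elongation** of a bar $[a,b]$ under a field $v$ is $(v(b)-v(a))\cdot(b-a)$. A **flex** is a locally Lipschitz field whose restriction to each bar is smooth and has constant tangential component.

Let $S$ be a finite set of points. A linear map $A:(\mathbb R^d)^S\to\mathbb R^m$ is **objective** if it vanishes on rigid motions. We write $A(v)$ for $A(v|_S)$. A truss **carries** $A$ if each component of $v\mapsto A(v)$ is a linear combination of its elongations.

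Synthesis by trusses, and the observation that two bars may cross harmlessly, go back to [5, 8, 14]. We need a version with a locally uniform estimate.

**Lemma 5.** Let $S\subset\partial Y$ be finite and nonempty, and let $A_0:(\mathbb R^d)^S\to\mathbb R^m$ be objective. There is a constant $C$ such that every objective $A$ sufficiently close to $A_0$ has a truss $\Gamma_A\subset Y\cup S$ with these properties:

1. $\Gamma_A$ carries $A$;
2. if $u$ is Lipschitz on $\overline Y$ and $A(u)=0$, there is a flex $v$ on $\overline Y$ with $v=u$ on $\partial Y$ and $\operatorname{Lip}v\le C\operatorname{Lip}u$.

*Proof.* We work with frameworks whose nodes are distinct points of $Y\cup S$. A *motion* assigns a vector $U_a$ to each node $a$ so that all elongations vanish. New nodes are always chosen in $Y$ and distinct from earlier ones.

**Step 1: a framework with pins.** At first we ignore crossings and allow *pinned* nodes, at which $U=0$. A node $z$ becomes a *slider* with direction $\mu\ne0$ when it is joined to $d-1$ nearby pinned nodes along a basis of $\mu^\perp$. This imposes exactly $U_z\in\mathbb R\mu$.

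Let $a,b$ be nodes, let $\nu,\nu'$ be nonzero vectors pointing into $Y$ from $a,b$, and let $\lambda\in\mathbb R$. We show how to impose exactly the relation

$$
\nu'\cdot U_b=\lambda\,\nu\cdot U_a. \tag{3}
$$

Place sliders with directions $\nu,\nu'$ at $a'=a+s\nu$ and $b'=b+s'\nu'$, with $s,s'>0$ small. Add the bars $aa'$ and $bb'$. They force

$$
U_{a'}=(\nu\cdot U_a)\,\nu/|\nu|^2,\qquad U_{b'}=(\nu'\cdot U_b)\,\nu'/|\nu'|^2 .
$$

Choose $z$ so that $z-a'$ and $z-b'$ are linearly independent and $\nu\cdot(z-a')\ne0\ne\nu'\cdot(z-b')$. Choose $\mu$, depending affinely on $\lambda$, with

$$
\mu\cdot(z-a')=\frac{\nu\cdot(z-a')}{|\nu|^2},\qquad\mu\cdot(z-b')=\lambda\,\frac{\nu'\cdot(z-b')}{|\nu'|^2}.
$$

Then $\mu\neq0$. Make $z$ a slider with direction $\mu$, so that $U_z=t\mu$, and add the bars $za'$ and $zb'$. They say that $t=\nu\cdot U_a$ and $\lambda t=\nu'\cdot U_b$. This is (3).

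At each $a\in S$ choose a basis of inward directions $\nu$. The numbers $\nu\cdot U_a$ form coordinates $t_1,\dots,t_N$ on $(\mathbb R^d)^S$. For each row $\sum_k\lambda_kt_k$ of $A$, take new nodes $y_1,\dots,y_N$ and use (3) to impose

$$
\mathbf e_1\cdot U_{y_k}=\lambda_kt_k\quad(k\ge1),\qquad\mathbf e_2\cdot U_{y_k}=(\mathbf e_1+\mathbf e_2)\cdot U_{y_{k-1}}\quad(k\ge2).
$$

Two more bars to pinned nodes impose $\mathbf e_2\cdot U_{y_1}=0$ and $(\mathbf e_1+\mathbf e_2)\cdot U_{y_N}=0$. These equations are solvable exactly when $\sum_k\lambda_kt_k=0$.

The motions therefore restrict on $S$ to exactly $\ker A$. The formulas show that each $U\in\ker A$ extends to a motion of size at most $C|U|$, uniformly for $A$ near $A_0$. As $A$ varies near $A_0$, only the pinned nodes attached to the sliders $z$ need to move, and they can be moved continuously.

**Step 2: removing the pins and reaching general position.** A *body* on a set $Z$ of nodes consists of $d$ new nodes $z_1,\dots,z_d$, joined to each other and to every node of $Z$. We require $z_1,\dots,z_d,a$ to be affinely independent for each $a\in Z$.

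The motions of a body are the restrictions of rigid motions. Indeed, this holds for each simplex $z_1\dots z_da$, and two rigid motions that agree on a hyperplane coincide.

Replace every bar $ab$ by a body on $\{a,b\}$. Replace all the pin conditions by one body on the set of pinned nodes. On the old nodes, the new motions are exactly the old motions plus rigid motions. Since $A$ is objective, the new motions still restrict on $S$ to $\ker A$, and the uniform extension bound persists. A linear functional that vanishes on the common kernel of the elongations is a combination of them. Hence the resulting truss $\Gamma_A$ carries $A$. Each bar has an endpoint in $Y$, so $\Gamma_A\subset Y\cup S$.

For $A=A_0$ we can also arrange the following property.

$(*)$ A node lies only on the bars of which it is an endpoint. Any other point lies on at most two bars, and two such bars are not parallel.

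To do so, start with the old nodes and no bars. Add the new nodes one at a time, each with its bars to the nodes already present. Choose each new node off all lines through two points that are existing nodes or crossing points. Choose it also off the finitely many affine subspaces that would violate the required independence. This preserves $(*)$. For $A$ near $A_0$, keep the new nodes where they are.

**Step 3: extension to a flex.** Let $A(u)=0$. After subtracting a constant, $|u|\le C\operatorname{Lip}u$. Extend $u|_S$ to a motion $U$ with $|U|\le C\operatorname{Lip}u$.

Cover $\overline Y$ by finitely many open balls $B_k$ with centres $q_k$. Choose them so that, for $A=A_0$, the closure of $B_k$ meets only bars containing $q_k$ and contains no node other than $q_k$. For $A$ near $A_0$, each ball still misses the bars and nodes that it missed before.

Define vectors $V_k$ as follows. If $q_k$ is a node for $A_0$, let $V_k$ be the value of $U$ at the corresponding node for $A$. Otherwise $q_k$ lies on at most two bars for $A_0$. In that case choose $V_k$ to have the same tangential component as $U$ on each of the corresponding bars for $A$. By $(*)$ this is possible with $|V_k|\le C|U|$.

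Let $(\chi_k)$ be a fixed smooth partition of unity subordinate to the balls, and put $w=\sum_k\chi_kV_k$. Then $w$ is a flex, $w=u$ on $S$, and $\operatorname{Lip}w\le C\operatorname{Lip}u$.

The function $\operatorname{dist}(\cdot,\partial Y)$ is concave on $\overline Y$, and the interior nodes stay away from $\partial Y$. Therefore $\operatorname{dist}(x,S)\le C\operatorname{dist}(x,\partial Y)$ on $\Gamma_A$, uniformly in $A$. It follows that the function equal to $w-u$ on $\Gamma_A$ and to $0$ on $\partial Y$ has Lipschitz constant at most $C\operatorname{Lip}u$. Extend it to $\overline Y$ by McShane's theorem and add $u$. ∎

## 3. Proof of Theorem 1

**Proposition 6.** Let $u_1,\dots,u_n\in W^{1,p}$. Let $\ell:W^{1,p}\to\mathbb R^m$ be a bounded linear map vanishing on $\mathcal R$ and on every $u_i$. For each $\varepsilon>0$ there are a finite union $K\subset\Omega$ of disjoint closed cubes and fields $v_i\in V(K)\cap(u_i+W_0^{1,p})$ such that

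$$
|K|\le\varepsilon,\qquad\|v_i-u_i\|_{1,p}\le\varepsilon,\qquad|\ell(v)|\le\varepsilon\|v\|_{1,p}\quad\text{for all }v\in V(K).
$$

This implies Theorem 1. Take a dense sequence in $V$ containing the prescribed countable set, and a dense sequence in the annihilator of $V$. Apply the proposition to the first $n$ terms of each, with $\varepsilon=1/n$. Weak limits are then annihilated by $V^\perp$, which gives assertion 1. Assertion 2 follows by density.

The main idea of the proof is a thin cable that follows the deformation of the matrix while transmitting a separate signal. The signal is stored in arbitrarily small internal elongations.

*Proof of Proposition 6.* Since $\mathcal R\subset V(K)$, we may assume by linearity that the $u_i$ are independent modulo $\mathcal R$. It suffices to obtain the estimates with $C(d,p)\varepsilon$ in place of $\varepsilon$.

Every modification below preserves boundary traces. In particular, the Meyers–Serrin construction approximates any $u\in W^{1,p}$ by fields in $C^\infty(\Omega)\cap(u+W_0^{1,p})$.

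**Step 1: pads.** Let $\omega\Subset\Omega$ be open and connected, let $0<\theta<1/4$, and let $h>0$ be small. Consider the closed cells of the grid $h\mathbb Z^d$ that meet $\omega$. Let $X$ be their set of vertices. The union of their edges is connected, and we call it the *skeleton*. Define the *pads*

$$
P_x=x+[0,\theta h]^d\quad(x\in X),\qquad P=\bigcup_{x\in X}P_x .
$$

Let $\Pi_xv$ be the $L^2(P_x)$-projection of $v$ onto $\mathcal R$, and put $\hat v(x)=(\Pi_xv)(x)$.

We claim that, for suitable $\omega,\theta,h$, there are an objective map $L:(\mathbb R^d)^X\to\mathbb R^m$ and locally Lipschitz fields $u_i'$, constant on each pad, with

$$
|P|<\varepsilon,\qquad\|u_i'-u_i\|_{1,p}<\varepsilon,\qquad L(u_i')=0,\qquad|\ell(v)-L(\hat v)|\le\varepsilon\|v\|_{1,p}. \tag{4}
$$

Choose a bounded linear $\pi:W^{1,p}\to\mathbb R^n$ that vanishes on $\mathcal R$ and has $\pi(u_i)=\mathbf e_i$. Fix $\kappa>0$. By Korn's inequality and the Hahn–Banach theorem, each component of $(\ell,\pi)$ has the form $\int\sigma:e(v)$ with $\sigma\in L^{p'}(\Omega;\mathbb S)$. It is therefore within $\kappa$ in norm of a functional

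$$
v\mapsto-\int_\Omega\operatorname{div}\sigma\cdot v\,dx,\qquad\sigma\in C_c^\infty(\Omega;\mathbb S). \tag{5}
$$

Choose $\omega$ to contain the supports of these fields $\sigma$.

Approximate $u_i$ within $\kappa$ by a field $\tilde u_i$ smooth in $\Omega$. Put

$$
u_i'=\tilde u_i+\sum_{x\in X}\chi_x\,(\tilde u_i(x)-\tilde u_i),
$$

where $\chi_x=1$ on $P_x$, $\chi_x$ is supported in $x+[-\theta h,2\theta h]^d$, and $|\nabla\chi_x|\le C/(\theta h)$. The correction has bounded gradient and is supported on a set of volume at most $C\theta^d$. We can therefore fix $\theta$ so that $\|u_i'-u_i\|_{1,p}<2\kappa$ and $|P|<\kappa$ for all small $h$.

Let $Iv$ be the multilinear interpolant of $\hat v$ on the grid cells. The operator $I$ reproduces rigid motions. By scaling, its $L^p$ norm on a cell $x+[0,h]^d$ is at most $C_\theta\|v\|_{L^p(x+[0,2h]^d)}$. Poincaré's inequality then gives

$$
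\|Iv-v\|_{L^p(\omega)}\le C_\theta\,h\,\|\nabla v\|_p .
$$

Replace $v$ by $Iv$ in (5) and take $h$ small. We obtain maps $\ell',\pi'$, within $C\kappa$ of $\ell,\pi$, that are objective functions of $\hat v$.

Let $B$ and $N$ be the matrices with columns $\ell'(u_i')$ and $\pi'(u_i')$. As $\kappa\to0$, $B$ tends to $0$ and $N$ to the identity. For small $\kappa$, the map $L(\hat v)=\ell'(v)-BN^{-1}\pi'(v)$ satisfies (4). Here we use that $\widehat{u_i'}=u_i'$ on $X$. All these objects are now fixed.

**Step 2: the cable.** We construct a truss $\Gamma\subset\Omega$ that carries $L$ and meets $P$ in finitely many points. We also construct flexes $u_i''$ of $\Gamma$ with

$$
u_i''=u_i'\text{ on }P,\qquad\|u_i''-u_i'\|_{1,p}<\varepsilon. \tag{6}
$$

Let $h/\delta$ be a large integer. Let $\mathcal C$ be the family of open cubes $y+(-\delta,0)^d$, where $y\in\delta\mathbb Z^d$ lies on the skeleton. These cubes are connected through common faces, and their vertices include $X$. Their total volume is $O(\delta^{d-1})$. They miss $P$: since $d\ge2$, each of their points has a coordinate in $h\mathbb Z+(-\delta,0)$.

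A field on the vertices that is rigid on the vertices of each cube is globally rigid, because a common face spans a hyperplane. Taking annihilators, we can write

$$
L=\sum_{Z\in\mathcal C}L_Z,
$$

where $L_Z$ is objective and depends only on the values at the vertices of $Z$. We need no bound on the $L_Z$.

Mark distinct points $a_1,b_1,\dots,a_m,b_m$ in the relative interior of each face of $Y$, with opposite faces marked by translation. Copy this marking to the cubes of $\mathcal C$. For a face $\phi$ shared by two cubes, define the objective map

$$
s_\phi(v)=\Big((v(b_k)-v(a_k))\cdot\frac{b_k-a_k}{|b_k-a_k|}\Big)_{k=1}^m ,
$$

using the points marked on $\phi$. Give $\phi$ opposite signs $\epsilon_{Z\phi}=\pm1$ in its two cubes. For $\eta>0$, set

$$
A_Z=\sum_\phi\epsilon_{Z\phi}\,s_\phi-\eta L_Z ,
$$

where the sum runs over the shared faces of $Z$.

Rescale $Z$ to $Y$, and let $S$ consist of the vertices and the marked points. For $\eta=0$, the map $A_Z$ belongs to a list of at most $3^{2d}$ maps that does not depend on $\delta$. So, if $\eta$ is small enough depending on $\delta$, Lemma 5 applies to every $A_Z$ **with a constant independent of $\delta$**.

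Let $\Gamma$ be the union of the resulting trusses. It meets $P$ in finitely many points. It carries $L$, because $\sum_ZA_Z=-\eta L$.

Fix $u=u_i'$. We have $\sum_ZL_Z(u)=0$ by (4). Using a spanning tree of the adjacency graph of $\mathcal C$, we find $t_\phi\in\mathbb R^m$ with

$$
\sum_\phi\epsilon_{Z\phi}\,t_\phi=\eta L_Z(u)\quad\text{for all }Z,\qquad|t_\phi|\le\eta\sum_Z|L_Z(u)| .
$$

We take $\eta$ small enough that also $|t_\phi|\le\delta$ for each of the $n$ fields. Moreover $|s_\phi(u)|\le C\delta$.

Add to $u$ bumps of height $O(\delta)$, supported in balls of radius $c_0\delta$ around the points $b_k$ of the shared faces. Here $c_0$ is small and depends only on the marking of $Y$. We can choose the bumps so that the resulting field $\tilde u$ has $s_\phi(\tilde u)=t_\phi$. The values at the vertices and on $P$ are unchanged, so $A_Z(\tilde u)=0$ for every $Z$.

Apply Lemma 5 in each cube. This gives a flex $u_i''$ of $\Gamma$ that equals $u_i'$ on $P$ and outside the closed cubes. Its gradient in the cubes is bounded independently of $\delta$. Hence $\|u_i''-u_i'\|_{1,p}^p\le C\delta^{d-1}$, and (6) holds for small $\delta$. Fix $\delta$, $\eta$ and $\Gamma$.

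**Step 3: fibres.** We thicken the bars into inextensible, perfectly flexible fibres. This is the regime $k=\infty$, $\kappa=0$ of [1]. For small $r>0$, put

$$
T_r=P\cup(\Gamma+[0,r]^d),\qquad v^r(x)=r^{-d}\int_{x+[0,r]^d}v .
$$

Constants in this step do not depend on $r$.

Let $\gamma=[a,b]$ be a bar with unit direction $\tau$. Integrating the derivative of $\tau\cdot v^r$ along $\gamma$ gives

$$
|\tau\cdot(v^r(b)-v^r(a))|\le Cr^{1-d}\int_{\gamma+[0,r]^d}|e(v)|\le Cr^{(1-d)/p}\|e(v)\|_{L^p(T_r)}.
$$

Since $\Gamma$ carries $L$, the same bound holds for $|L(v^r)|$. For $x\in X$, the one-dimensional Sobolev inequality on lines parallel to $\mathbf e_1$, followed by Korn's inequality on $P_x$, gives

$$
|(v-\Pi_xv)^r(x)|\le Cr^{(1-d)/p}\|v-\Pi_xv\|_{W^{1,p}(P_x)}\le Cr^{(1-d)/p}\|e(v)\|_{L^p(P_x)}.
$$

Also $|(\Pi_xv)^r(x)-\hat v(x)|\le Cr\|v\|_p$. Therefore

$$
|L(\hat v)|\le C_1r\|v\|_p+C_1r^{(1-d)/p}\|e(v)\|_{L^p(T_r)}\qquad\text{for all }v\in W^{1,p}. \tag{7}
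$$

Next let $u=u_i''$. We construct $u_r\to u$ in $W^{1,p}$ with

$$
r^{1-d}\int_{T_r}|e(u_r)|^p\to0. \tag{8}
$$

Subdivide the bars so that they meet each other and $P$ only at endpoints. On a bar $\gamma$, write $u(a+t\tau)=c_\gamma\tau+z(t)$, where $c_\gamma$ is constant and $z\perp\tau$ is smooth. For $y\perp\tau$, define the bending field

$$
u_\gamma(a+t\tau+y)=(c_\gamma-y\cdot z'(t))\,\tau+z(t).
$$

It equals $u$ on $\gamma$, and $e(u_\gamma)=-(y\cdot z'')\,\tau\otimes\tau$.

Fix a small $\lambda>0$, and let $\gamma^\lambda$ be $\gamma$ with end pieces of length $\lambda$ removed. Let $\chi_\gamma$ be a cutoff that equals $1$ within distance $\sqrt d\,r$ of $\gamma^\lambda$, vanishes beyond twice that distance, and has $|\nabla\chi_\gamma|\le C/r$. For small $r$, the supports are disjoint from each other and from $P$. Put

$$
u_{r,\lambda}=u+\sum_\gamma\chi_\gamma(u_\gamma-u).
$$

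Since $|u_\gamma-u|\le Cr$ on the support of $\chi_\gamma$, the correction has gradient bounded independently of $r$ and $\lambda$. So it tends to zero in $W^{1,p}$ as $r\to0$.

The strain of $u_{r,\lambda}$ vanishes on $P$ and is $O(r)$ on each $\gamma^\lambda+[0,r]^d$. The rest of $T_r$ has volume at most $C(\lambda+r)r^{d-1}$, and the strain is bounded there. The upper limit in (8) is thus at most $C\lambda$. Letting $\lambda\to0$ slowly with $r$ proves (8).

Now set $l=(C_1/\varepsilon)^pr^{1-d}$ and $T=T_r$, with $r$ small, and smooth the fields $u_r$. By (4) and (6)–(8), we obtain $l>2^{p-1}$, a compact $T\subset\Omega$ with $|T|<\varepsilon$, and fields $w_i$ smooth in $\Omega$, such that

$$
|\ell(v)|\le2\varepsilon\|v\|_{1,p}+\varepsilon\,l^{1/p}\|e(v)\|_{L^p(T)}\qquad\text{for all }v, \tag{9}
$$

$$
\|w_i-u_i\|_{1,p}<3\varepsilon,\qquad l^{1/p}\|e(w_i)\|_{L^p(T)}<\varepsilon. \tag{10}
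$$

**Step 4: rigid cubes.** Define $t\in(0,1/2)$ by $t^{1-p}=l$. For small $s$, take the closed cells of the grid $s\mathbb Z^d$ that meet $T$. Shrink each about its centre by the factor $1-t$, and let $K^s$ be the union of the shrunken cells. For small $s$ we have $K^s\subset\Omega$ and $|K^s|<\varepsilon$.

Suppose that $v^s\in V(K^s)$, $\|v^s\|_{1,p}=1$ and $v^s\rightharpoonup v$ along a sequence $s\to0$. The gaps between the shrunken cells belong to a periodic set of density $1-(1-t)^d\le dt$. For $\psi\in L^{p'}(T;\mathbb S)$ it follows that

$$
\Big|\int_T\psi:e(v)\Big|\le\limsup_{s\to0}\|\psi\|_{L^{p'}(T\setminus K^s)}\le(dt)^{1/p'}\|\psi\|_{L^{p'}(T)} .
$$

Since $l^{1/p}t^{1/p'}=1$, we get $l^{1/p}\|e(v)\|_{L^p(T)}\le d$. By (9), $|\ell(v)|\le(d+2)\varepsilon$. Weak compactness now shows that, for all small $s$,

$$
|\ell(v)|\le(d+3)\varepsilon\|v\|_{1,p}\qquad\text{for all }v\in V(K^s).
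$$

Finally let $w=w_i$. For a selected cell with centre $z$, let $\rho_z$ be the rigid motion with the same value and skew gradient at $z$ as $w$. Let $\chi_z$ be a cutoff that equals $1$ on the shrunken cell, vanishes outside the full cell, and has $|\nabla\chi_z|\le C/(st)$. Then

$$
w^s=w+\sum_z\chi_z(\rho_z-w)\in V(K^s).
$$

By Taylor's formula, the $p$-th power of the $W^{1,p}$ norm of each summand is at most

$$
C\,s^d\,(1+t^{1-p})\,\big(|e(w)(z)|+O(s)\big)^p,\qquad C=C(d,p).
$$

Summing and using (10),

$$
\limsup_{s\to0}\|w^s-w\|_{1,p}^p\le C\,l\int_T|e(w)|^p\le C\varepsilon^p .
$$

Take $K=K^s$ and $v_i=w_i^s$ with $s$ small. ∎

## 4. Proof of Theorem 2

We use two standard facts. Let $H$ be continuous with $0\le H\le C_0(1+|\xi|^p)$.

- The envelope $QH$ is quasiconvex as a function of the full gradients. It satisfies
$$
|QH(\xi)-QH(\xi')|\le C(1+|\xi|+|\xi'|)^{p-1}|\xi-\xi'|, \tag{11}
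$$
with $C$ depending only on $C_0,n,d,p$. See [7, Theorem 6.9 and Proposition 2.32].
- If $u^k\rightharpoonup u$ in $W^{1,p}$ and $\nabla u^k$ generates the Young measure $(\nu_x)$, then $\langle\nu_x,H\circ\operatorname{sym}\rangle\ge QH(e(u)(x))$ for almost every $x$. See [10].

### 4.1 Necessity

Let $F$ be the limit of $\mathcal G$-composites $E_k$. Then $F$ is lower semicontinuous and vanishes on $\mathcal R$. Let $\Delta$ be a $\mathcal G$-test, and take recovery sequences $u_j^k\to u_j\in\operatorname{dom}F$. The density of $E_k$ passes $\Delta$ at every point, so

$$
\sum_i\alpha_iE_k(c^i\cdot u^k)\le\sum_j\beta_jE_k(u_j^k).
$$

The Γ-liminf inequality shows that $F$ passes $\Delta$.

For a dilute reinforcement, the $u_j^k$ are bounded in $W^{1,p}$ by Korn's inequality, so $u_j\in W^{1,p}$. Let $T_k$ be the set on which the density differs from $f$. We may add $\int_{\Omega\setminus T_k}\Delta f(e(u^k))$ to the left side of the last inequality.

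Along a subsequence, $\nabla u^k$ generates a Young measure. Since $|T_k|\to0$, the sequence $1_{\Omega\setminus T_k}\nabla u^k$ generates the same one. The function $\Delta f$ is continuous, nonnegative and zero at $0$. Hence

$$
\liminf_k\int_{\Omega\setminus T_k}\Delta f(e(u^k))\ge\int_\Omega\langle\nu_x,\Delta f\circ\operatorname{sym}\rangle\,dx\ge\int_\Omega Q\Delta f(e(u)).
$$

This proves (2).

### 4.2 Sufficiency

Assume that $F$ satisfies the conditions in (a) or in (b). In either case $F$ passes every $\mathcal G$-test, so it is convex. In case (a), fix any $f\in\mathcal G$.

**Proposition 7.** Let $u_1,\dots,u_n\in\operatorname{dom}F$ and $0<\varepsilon<1$. Let $\Lambda$ be the maximum of $0$ and finitely many continuous affine minorants of $F$ on $L^p$. There are a $\mathcal G$-composite $E$ and fields $v_j$ such that

$$
E>\Lambda-3\varepsilon\ \text{ on }L^p,\qquad\|v_j-u_j\|_p<\varepsilon,\qquad E(v_j)<F(u_j)+3\varepsilon .
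$$

If $u_j\in W^{1,p}$, then $v_j=u_j$ on $\partial\Omega$. In case (b), the density of $E$ equals $f$ outside a set of measure less than $\varepsilon$, and is at least $|\xi|^p-1$ on that set.

This implies sufficiency. By separability, $F$ is the increasing limit of a sequence of such functions $\Lambda_n$. Choose a sequence $(u_j)$ that contains the prescribed countable set and is such that the points $(u_j,F(u_j))$ are dense in the graph of $F$ over its domain. Apply the proposition to $u_1,\dots,u_n$ and $\Lambda_n$ with $\varepsilon=1/(n+1)$.

Each $\Lambda_n$ is weakly continuous, so the liminf inequality holds even along weakly convergent sequences. Recovery sequences exist at each $u_j$, and hence everywhere by a diagonal argument.

*Proof of Proposition 7.* Let $M$ be the Lipschitz constant of $\Lambda$. We have $\Lambda(0)=0$. An affine minorant of $F$ is bounded above on $\mathcal R$, hence constant on it. So $\Lambda$ is invariant under addition of rigid motions.

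**Step 1: the available energies.** Let $\mathcal K$ be the convex cone of functions on $\mathbb R^n$ given by finite sums

$$
\Phi(c)=\sum_k\mu_k\,g_k(c\cdot\xi^k),\qquad\mu_k\ge0,\quad g_k\in\mathcal G,\quad\xi^k\in\mathbb S^n. \tag{12}
$$

Fix $\xi_0\in\mathbb S\setminus\{0\}$, and put $\Phi_0(c)=\varepsilon\sum_jf(c_j\xi_0)/f(\xi_0)$. Then $\Phi_0\in\mathcal K$ and $\Phi_0(\mathbf e_j)=\varepsilon$. Since $p>1$, there is $R\ge1$ such that

$$
\Phi_0(c)\ge M\big(1+\max_j\|u_j\|_p\big)|c|_1\qquad\text{for }|c|_1>R. \tag{13}
$$

Put $B=\{|c|_1\le R\}$ and $\eta=\varepsilon/(1+MR)$.

We next define a convex set $\mathcal P$ of convex functions of $c$, which describes the energy of the matrix. In case (a), let $\mathcal P=\{0\}$.

In case (b), approximate $u=(u_j)$ in $W^{1,p}$ by a locally Lipschitz $\bar u$ with the same trace. We can take $\bar u$ affine on each of finitely many disjoint open simplices $U_k\Subset\Omega$, $k\ge1$, and make $\int_{U_0}(1+|\nabla\bar u|^p)$ arbitrarily small on the remaining set $U_0$. To do this, smooth $u$ and then interpolate on a large compact subset, using a cutoff.

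For all $\mathcal G$-tests in $n$ variables with $\sum_j\beta_j\le1$, we have $0\le\Delta f\le C_0(1+|\xi|^p)$ with a single constant $C_0$. By (11), we can choose $\bar u$ so that $\|\bar u_j-u_j\|_p<\eta$ and, for all these tests at once,

$$
\int_{U_0}\Delta f(e(\bar u))+\int_{\Omega\setminus U_0}Q\Delta f(e(\bar u))\le\int_\Omega Q\Delta f(e(u))+\frac\varepsilon4. \tag{14}
$$

Let $\mathcal P$ be the convex hull of the functions

$$
\Psi(c)=\int_{U_0}f(e(c\cdot\bar u))+\sum_{k\ge1}|U_k|\int_Yf\big(c\cdot(e(\bar u)|_{U_k}+e(\varphi^k))\big)\,dy,\qquad\varphi^k\in W_0^{1,\infty}(Y)^n .
$$

Every $\Psi\in\mathcal P$ equals $E_f(c\cdot w)$ for some locally Lipschitz fields $w_j$ that have the traces of the $u_j$ and satisfy $\|w_j-u_j\|_p<\eta$. To see this, cut each $U_k$ by hyperplanes in the proportions of the convex combination. Fill each piece, up to a null set, with small disjoint cubes. Then add to $\bar u$ a rescaled copy of the relevant $\varphi^k$ in each cube.

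**Step 2: separation.** We claim that some $\Theta=\Psi+\Phi\in\mathcal P+\mathcal K$ satisfies

$$
\Theta(\mathbf e_j)<F(u_j)+\varepsilon\ \text{ for all }j,\qquad\Theta(c)>\Lambda(c\cdot u)-\varepsilon\ \text{ for all }c\in B. \tag{15}
$$

The argument is in the spirit of the factorization theorems in [9, 11] and of the duality for valued constraints in [6].

Suppose the claim fails. In $\mathbb R^n\times C(B)$, the convex set of pairs $((\Theta(\mathbf e_j))_j,\Theta|_B)$ then misses the open convex set defined by (15). The Hahn–Banach and Riesz theorems give numbers $\beta_j$ and a measure $\alpha$ on $B$, not all zero, that separate the two sets. The open set is unbounded downwards in $\mathbb R^n$ and upwards in $C(B)$, which forces $\beta_j\ge0$ and $\alpha\ge0$. Normalize so that $\sum_j\beta_j+\alpha(B)=1$. Then, for all $\Theta\in\mathcal P+\mathcal K$,

$$
\sum_j\beta_j\Theta(\mathbf e_j)-\int_B\Theta\,d\alpha\ge\sum_j\beta_jF(u_j)-\int_B\Lambda(c\cdot u)\,d\alpha+\varepsilon .
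$$

Partition $B$ into finitely many Borel sets of small diameter, and discard the $\alpha$-null ones. Let $\alpha_i$ be their masses and $c^i$ their barycentres. Each $\Theta$ is convex, so $\int\Theta\,d\alpha\ge\sum_i\alpha_i\Theta(c^i)$. Since $\Lambda$ is Lipschitz, a fine enough partition gives, for all $\Theta$,

$$
\sum_j\beta_j\Theta(\mathbf e_j)-\sum_i\alpha_i\Theta(c^i)\ge\sum_j\beta_jF(u_j)-\sum_i\alpha_i\Lambda(c^i\cdot u)+\frac\varepsilon2. \tag{16}
$$

Let $\Delta$ be the test with these data. Adding $\mu\,g(c\cdot\xi)$ to $\Theta$ adds $\mu\,\Delta g(\xi)$ to the left side of (16). Letting $\mu\to\infty$ shows that $\Delta g\ge0$ for every $g\in\mathcal G$. So $\Delta$ is a $\mathcal G$-test.

Now take the infimum of the left side of (16) over $\Theta\in\mathcal P$. In case (a) it is $0$. In case (b) it is the left side of (14). In both cases, the hypothesis on $F$ bounds it above by

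$$
\sum_j\beta_jF(u_j)-\sum_i\alpha_iF(c^i\cdot u)+\frac\varepsilon4 .
$$

Since $\Lambda\le F$, this contradicts (16). Thus (15) holds.

**Step 3: realizing $\Theta$ on a finite-dimensional space.** In case (b), let $w$ represent $\Psi$ as in Step 1, and put $a=1$. In case (a), take $w_j\in C^\infty(\Omega)\cap W^{1,p}$ with $\|w_j-u_j\|_p<\eta$, keeping the trace when $u_j\in W^{1,p}$, and take $a>0$ small. In both cases,

$$
\sup_{c\in B}|aE_f(c\cdot w)-\Psi(c)|<\varepsilon .
$$

Write $\Phi+\Phi_0$ in the form (12), with all $\mu_k>0$. Choose distinct points $y_k\in\Omega$. For small $s$, let $E_0$ have density $\mu_k|B(y_k,s)|^{-1}g_k$ on the ball $B(y_k,s)$, and density $af$ elsewhere. Let $\chi$ be a smooth cutoff equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Put

$$
v_j(x)=w_j(x)+\sum_k\chi\Big(\frac{x-y_k}s\Big)\big(w_j(y_k)+\xi_j^k(x-y_k)-w_j(x)\big). \tag{17}
$$

The balls contribute exactly $(\Phi+\Phi_0)(c)$ to $E_0(c\cdot v)$. The corrections in (17) have bounded gradients and supports of vanishing volume. So, for small $s$,

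$$
\|v_j-u_j\|_p<\eta,\qquad E_0(c\cdot v)\ge\Phi_0(c)\ \text{ on }\mathbb R^n,\qquad|E_0(c\cdot v)-(\Theta+\Phi_0)(c)|<\varepsilon\ \text{ on }B .
$$

By (15), $E_0(v_j)<F(u_j)+3\varepsilon$. For $c\in B$,

$$
E_0(c\cdot v)>\Lambda(c\cdot u)-2\varepsilon\ge\Lambda(c\cdot v)-2\varepsilon-MR\eta>\Lambda(c\cdot v)-3\varepsilon .
$$

For $c\notin B$, (13) gives $E_0(c\cdot v)\ge M\|c\cdot v\|_p\ge\Lambda(c\cdot v)$. Therefore

$$
E_0>\Lambda-3\varepsilon\qquad\text{on }V:=\operatorname{span}(v_1,\dots,v_n)+\mathcal R. \tag{18}
$$

**Step 4: imposing the constraint $V$.** Apply Theorem 1 to $V$, preserving the traces of the $v_j$. This gives sets $K_k$. We claim that, for large $k$,

$$
E_0>\Lambda-3\varepsilon\qquad\text{on }V(K_k). \tag{19}
$$

Otherwise there are $z_k\in V(K_k)$, along a subsequence, with $E_0(z_k)\le\Lambda(z_k)-3\varepsilon$. We may assume $\Pi z_k=0$. Korn's inequality gives $c\|z_k\|_{1,p}^p-C\le M\|z_k\|_p$, so $(z_k)$ is bounded in $W^{1,p}$. A weak limit lies in $V$, and by lower semicontinuity it violates (18).

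Fix $K=K_k$ with $k$ large. Since $E_0$ is continuous on $W^{1,p}$, we can replace the $v_j$ by nearby fields in $V(K)$. Their traces and the strict bounds on $\|v_j-u_j\|_p$ and $E_0(v_j)$ are preserved.

Choose any $g\in\mathcal G$, and let $E^l$ be $E_0$ with its density on $K$ replaced by $lg$. Then $E^l(v_j)=E_0(v_j)$. We claim that $E^l>\Lambda-3\varepsilon$ everywhere, **for all sufficiently large $l$**.

Otherwise take violating fields $z_l$ with $\Pi z_l=0$, along a sequence $l\to\infty$. As before they are bounded in $W^{1,p}$, and so are their energies. A weak limit $z$ has $\int_Kg(e(z))=0$, so $z\in V(K)$. Lower semicontinuity of the energy on $\Omega\setminus K$ gives $E_0(z)\le\Lambda(z)-3\varepsilon$. This contradicts (19).

Take $E=E^l$ with $l$ large. The balls and $K$ have arbitrarily small volume, and the weights on them are arbitrarily large. Every sufficiently large multiple of a law is at least $|\xi|^p-1$. This gives the last assertion of the proposition and completes the proof of Theorem 2. ∎

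## 5. Proofs of Theorem 3 and Corollary 4

*Proof of Theorem 3.* We first identify the tests. Let $\Delta$ be passed by the scalar function $|t|^p$. If $\beta_j=0$, then $c_j^i=0$ for all $i$, and we may discard the index $j$. The matrix

$$
A_{ij}=\alpha_i^{1/p}\,c_j^i\,\beta_j^{-1/p}
$$

is then a contraction of $\ell^p$. For a $p$-homogeneous function, $\Delta$ is the matrix inequality for $A$ at the vectors $\beta_j^{1/p}u_j$. Conversely, $p$-homogeneity and the matrix inequalities are expressed by tests that $|t|^p$ passes. So $(K_p)$ is equivalent to passing all tests that $|t|^p$ passes.

A power law passes no other tests, since its restriction to a line is a positive multiple of $|t|^p$. The envelope $Q$ commutes with the rescaling above. Hence, for $\mathcal G=\{f,g\}$, the conditions of Theorem 2 are exactly those of Theorem 3.

It remains to show that two phases suffice. We make two changes in the proof of Proposition 7.

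First, let $\mathcal K$ be the cone of finite sums $\sum_k|c\cdot t^k|^p$ with $t^k\in\mathbb R^n$. It contains $\Phi_0$. Step 2 now shows that $|t|^p$ passes $\Delta$. So $\Delta$ is again a $\mathcal G$-test, and (15) follows.

Second, in Step 3 write $\Phi+\Phi_0=\sum_k|c\cdot t^k|^p$, and take the homogeneous energy $E_0=aE_f$. Use (17) with $\xi^k=0$, which makes the fields constant on the balls. Choose $\zeta\in C_c^\infty(B(0,1);\mathbb R^d)$ with $a\int f(e(\zeta))=1$, and add to $v_j$ the field

$$
\sum_kt_j^k\,s^{1-d/p}\,\zeta\Big(\frac{x-y_k}s\Big).
$$

Its $L^p$ norm is $O(s)$. By homogeneity, the $k$-th ball contributes exactly $|c\cdot t^k|^p$ to $E_0(c\cdot v)$. All conclusions of Step 3 therefore hold.

Step 4 now produces the two phases $af$ and $lg$, with $a=1$ in case (b). At each stage of the approximation, every sufficiently large $l$ works. Running through the stages slowly enough, we can use the prescribed sequence $l_n$. ∎

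*Proof of Corollary 4.*

**1.** The functional $G$ is convex, hence weakly lower semicontinuous on $W^{1,p}$. By Korn's inequality, $E_f+G$ is lower semicontinuous on $L^p$. Inequality (2) holds because $G$ passes $\Delta$ and $Q\Delta f\le\Delta f$. Apply Theorem 2(b) or Theorem 3(b).

**2.** Nonnegative quadratic forms satisfy $(K_2)$. Conversely, $(K_2)$ gives $F(u+v)+F(u-v)\le2F(u)+2F(v)$. Applying this to $u+v$ and $u-v$ gives equality, so $F$ is quadratic. The first assertion now follows from Theorem 3(a).

For the second, the choice $A=0$ in Theorem 3(b) gives $F\ge E_f$. Conversely, if $F\ge E_f$, then $F-E_f$ is a nonnegative quadratic form on $\operatorname{dom}F$. It therefore passes all the tests, and (2) follows as in part 1.

**3.** Necessity is clear. Let $\Delta$ be passed by all laws. For $b\ge0$, apply it to $(\xi_{11}-b)_++\eta|\xi|^p$ and let $\eta\to0$. We find that $t\mapsto(t-b)_+$ passes $\Delta$.

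Passing a test is preserved by sums, composition with linear maps, partial minimization and increasing limits. For linear functionals $\lambda_k$ and numbers $b_k\ge0$,

$$
\max\big(0,\max_k(\lambda_k(u)-b_k)\big)=\min_{t\in\mathbb R}\Big[t_++\sum_k(\lambda_k(u)-t-b_k)_+\Big].
$$

Every convex lower semicontinuous $F\ge0$ with $F(0)=0$ is an increasing limit of such maxima. So it passes $\Delta$, and Theorem 2(a) applies.

**4.** For a composite $E$ on $Y$, the periodic homogenized law is

$$
W_E(\xi)=\inf\{E(\xi x+\varphi):\varphi\in W^{1,p}_{\rm per}(Y)\}.
$$

It inherits $(K_p)$ by partial minimization, and so do pointwise limits of such laws.

Conversely, let $W$ satisfy $(K_p)$, and fix $a>0$. By part 1 with $\Omega=Y$ and matrix law $af$, the functional $\int_Y(af+W)(e(u))$ is the limit of equicoercive two-phase composites $E_n$. We may require that the fields $\xi x$ with rational $\xi$ have recovery sequences with the same trace. For these $\xi$,

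$$
\limsup_nW_{E_n}(\xi)\le(af+W)(\xi).
$$

Almost minimizing periodic fields of mean zero are bounded in $W^{1,p}$ by Korn's inequality. The Γ-liminf inequality and Jensen's inequality then give $\liminf_nW_{E_n}(\xi)\ge(af+W)(\xi)$.

Finite convex functions that converge on a dense set converge locally uniformly. So $W_{E_n}\to af+W$ locally uniformly. Let $a\to0$ and take a diagonal sequence. ∎
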